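# Convex regression: the exact limit distribution and the first Painlevé equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The pointwise limit of the least-squares estimator of a convex (alternatively, concave) function is the second derivative of the "invelope" of integrated Brownian motion plus $t^4$. This process has been known only implicitly, through its optimality conditions. We determine its law. Its knots are isolated, and its successive linear pieces are generated by a Markov chain. We give the joint density of any number of consecutive pieces in terms of an explicit kernel and the unique positive fixed point of that kernel. The kernel is built from the tritronquée solution of the first Painlevé equation, which takes the place of the Airy function in Groeneboom's theory for monotone estimators. As consequences, we obtain the limit densities of the estimator and of the pivots used for confidence intervals, we find the exact exponential rates of the two tails of the estimator's limit, and we disprove a symmetry conjecture of Deng, Han and Sen.

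**Contents.** 1 Introduction. 2 Excursions of integrated Brownian motion. 3 Limit process for convex regression. 4 Asymptotics. 5 Conclusions and related problems. A Appendix.

## 1 Introduction

Shape-constrained estimators need no tuning parameter, but their limit distributions are not Gaussian, and inference requires knowing what these distributions are. Under monotonicity the answer is classical. Chernoff [4] expressed the limit density through a solution of the heat equation. Groeneboom [8] described the whole limit process as a Markov jump process, with rates given by Airy functions. This paper gives the corresponding description under convexity.

Consider observations $y_i=r_0(i/n)+\epsilon_i$, $i=1,\dots,n$, with $r_0$ convex and i.i.d. centered sub-Gaussian errors of variance $\sigma^2$. (The concave case follows by changing signs.) Let $\widehat r_n$ be the convex least-squares estimator. For a two-sided Brownian motion $W$ and $\lambda>0$, put $Y(t)=\int_0^tW(s)\,ds+\lambda t^4/24$. Groeneboom, Jongbloed and Wellner [9, 10] showed that there is a unique process $H$, the *invelope*, with
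$$H\ge Y,\qquad H''\text{ convex},\qquad \int(H-Y)\,dH'''=0, \tag{1}$$
and that, for $\lambda=24$ and $r_0''(x_0)>0$,
$$\big(24/(\sigma^4r_0''(x_0))\big)^{1/5}\,n^{2/5}\big(\widehat r_n(x_0)-r_0(x_0)\big)\to_d U:=H''(0). \tag{2}$$
The same process governs convex density estimation [10], log-concave density estimation [1] and convex hazard estimation [12].

Little is known about $H$ beyond (1). The set where $H$ touches $Y$ has Lebesgue measure zero [9], but it was left open whether its points are isolated. Doss [6], in developing likelihood ratio inference for $r_0(x_0)$, therefore had to allow for uncountably many knots, and he obtained critical values by simulation. Deng, Han and Sen [5] based confidence intervals on the pivot $\mathbb L=\sqrt{|I|}\,H''(0)$, where $I$ is the interval between the touch points on either side of $0$. They proved tail bounds of exponential type, simulated the law of $\mathbb L$, and conjectured that it is symmetric. To our knowledge, no formula has been available for any of these distributions.

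To state our results, let $\xi_j,\xi_j'$ be independent standard normal variables, and define
$$Z(t)=\sqrt2\sum_{j\ge1}\frac{\xi_j\cos2\pi jt+\xi_j'\sin2\pi jt}{(2\pi j)^2},\qquad A=\max Z,$$
$$g_0(L)=(2\pi L^3)^{-1/2},\qquad g(L)=g_0(L)\,E\exp(-\lambda L^{5/2}A).$$
If $\tau_*$ minimizes $Z$, let $e_L(t)=L^{3/2}\{Z(\tau_*+t/L)-Z(\tau_*)\}$ for $0\le t\le L$. Since $Z$ is symmetric and integrates to zero, $\int e_L=_dL^{5/2}A$.

We describe $H$ through the error process $u(t)=H''(t)-\lambda t^2/2$ and the residual $D=H-Y$. Where $H''$ is linear, $u$ follows an arc $\gamma_{x,q}(t)=x+qt-\lambda t^2/2$. An arc of length $L$ receives the matrix weight
$$w(x,q,L)=L\,g(L)\exp\Big\{-\frac12\int_0^L\gamma_{x,q}^2\Big\}J(L),\qquad J(L)=\begin{pmatrix}L/3&L^2/12\\1&L/3\end{pmatrix}.$$
For $f=(f_0,f_1)^{\mathsf T}:\mathbb R^2\to[0,\infty]^2$, define
$$Kf(x,p)=\int_p^\infty\!\!\int_0^\infty w(x,q,L)\,f\big(\gamma_{x,q}(L),\,q-\lambda L\big)\,dL\,dq,$$
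and let $f^*(x,q)$ be the row vector $(f_1(x,-q),f_0(x,-q))$.

**Theorem 1.**

1. *If $f\ge0$ is continuous, compactly supported and not identically zero, then $K^nf$ converges a.e. to a finite, strictly positive solution $h$ of $Kh=h$. Every nonnegative, a.e. finite solution is a multiple of $h$.*
2. *Almost surely, $\{H=Y\}$ is locally finite, is unbounded in both directions, and equals the set of jumps of $H'''$ (the knots).*
3. *For a suitable normalization of $h$ and every $m\ge1$, the expected number per unit length of runs of $m$ consecutive arcs of $u$, with initial value in $dx_0$, initial slopes in $dq_j$ and lengths in $dL_j$, is*
$$h^*(x_0,q_1)\,w(x_0,q_1,L_1)\cdots w(x_{m-1},q_m,L_m)\,h(x_m,p_m)\prod_{j<m}1\{q_{j+1}>p_j\}\;dx_0\prod_{j\le m}dq_j\,dL_j. \tag{3}$$
*Here $x_j=\gamma_{x_{j-1},q_j}(L_j)$ and $p_j=q_j-\lambda L_j$.*
4. *Given $u$, the pieces of $D$ between knots are independent. A piece of length $L$ has the law of $e_L$, weighted by $\exp(-\lambda\int e_L)$ and normalized.*

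Theorem 1 specifies the law of the entire process. If the matrix index is regarded as a hidden binary label, the value and left slope at successive knots form a Markov chain with kernel $K(s,ds')h(s')/h(s)$. The function $h$ plays the role of Chernoff's solution of the heat equation. We do not have it in closed form, but part 1 gives it as a limit of finite-dimensional integrals. The only nonelementary ingredient of these integrals is $g$, which the next theorem identifies.

**Theorem 2.** *The function $G(s)=\int_0^\infty\{g_0(L)-e^{-sL}g(L)\}\,dL$, $s>0$, is the unique solution of*
$$\frac\lambda6G''(s)=2s-G(s)^2,\qquad G(s)=\sqrt{2s}+O(s^{-2})\quad(s\to\infty). \tag{4}$$
*Moreover, with $a_1=1$ and $a_k=2(5k-4)(5k-6)a_{k-1}+\sum_{i=1}^{k-1}a_ia_{k-i}$,*
$$g(L)=g_0(L)\Big\{1+4\sqrt\pi\sum_{k\ge1}\frac{a_k}{\Gamma((5k-1)/2)}\Big(-\frac{\lambda L^{5/2}}{96\sqrt2}\Big)^k\Big\}. \tag{5}$$

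With $\beta=(12/\lambda^2)^{1/5}$, the substitution $G(s)=-\lambda\beta^2y(-\beta s)$ turns (4) into the first Painlevé equation $y''=6y^2+t$, and $y$ is Boutroux's tritronquée solution [15]. The same numbers $a_k$ occur in the limit law of the Wiener index of random trees [13, 14], and their connection with Painlevé I is known [7]. The maximum of $Z$ was studied in [11]. Its Brownian analog has the Airy distribution [17].

Several of our tools are adapted from earlier work. The splitting of a path at its minimum is in the spirit of Millar [19], and the construction of $e_L$ follows Vervaat [23]. The convex minorant of integrated Brownian motion was analyzed by Sinai [22], Carraro and Duchon [3] and Bertoin [2]. Meyer and Woodroofe [18] used Stein's identity to count the pieces of shape-restricted estimators. The splitting of a positive kernel is due to Nummelin [20].

In Section 2 we decompose integrated Brownian motion at its local minima and prove Theorem 2. In Section 3 we find the exact law of the least-squares estimator on a circle (Theorem 3), and then pass to $\mathbb R$ to prove Theorem 1. Section 4 gives the statistical consequences, and Section 5 discusses related problems. The Appendix states the results that we quote.

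Throughout, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$, $\dot W$ is white noise, and $W(f)=\int f\,dW$. Constants $c,C$ may depend on $\lambda$.

## 2 Excursions of integrated Brownian motion

### 2.1 Local minima

If $\omega'$ is a Brownian motion, then $(\omega,\omega')$ is a Markov process on $\mathbb R^2$. Let $B_t(z,z')$ be the law of its bridge from $z$ to $z'$ in time $t$, multiplied by the transition density. We use two $\sigma$-finite measures on paths.

Under $\mathbf P$, the state $(\omega(0),\omega'(0))$ has Lebesgue distribution and $\omega'-\omega'(0)$ is a two-sided Brownian motion. This measure is invariant under time shifts, time reversal and the addition of affine functions.

On the circle of length $T$ we use $\Lambda_T=\int B_T(z,z)\,dz$. Let $Z_T=_dT^{3/2}Z(\cdot/T)$ be the periodic function with integral zero and $Z_T''=T^{-1}W(1)-\dot W$. Then
$$\Lambda_T[F]=g_0(T)\int_{\mathbb R}EF(Z_T+c)\,dc. \tag{6}$$
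Indeed, the condition $\omega'(T)=\omega'(0)$ contributes the density $(2\pi T)^{-1/2}$. Integrating the condition $\omega(T)=\omega(0)$ over $\omega'(0)$ contributes $1/T$, and makes $\omega'$ a Brownian bridge minus its mean.

Let $\mathbf Q$ be either measure, and let $\chi$ be smooth and compactly supported or periodic. The Cameron–Martin formula reads
$$\mathbf Q[F(\omega)]=\mathbf Q[R_\chi(\omega)F(\omega-\chi)],\qquad R_\chi(\omega)=\exp\{\langle\chi^{(4)},\omega\rangle-\tfrac12\|\chi''\|^2\}. \tag{7}$$
By Fubini's theorem, an event is null if it meets each line $\{\omega+c\chi:c\in\mathbb R\}$ in at most one point. We use this to rule out ties. For example, the minima over two disjoint compact sets differ a.e.

Fix $r>0$. Call $\tau$ an *$r$-minimum* if $\omega(\tau)<\omega(t)$ for $0<|t-\tau|\le r$. Its *level* is $\omega(\tau)$. Its *germs* are the restrictions of $\omega(\tau+\cdot)-\omega(\tau)$ to $[-r,0]$ and $[0,r]$.

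**Lemma 1.** *There are finite measures $n^-,n^+$ such that, under $\mathbf P$, the locations, levels and germs of the $r$-minima have intensity $d\tau\,dy\,n^-\otimes n^+$.*

*Proof.* By invariance the intensity has the form $d\tau\,dy\,m$, and we can work modulo additive constants. The set of paths for which $\omega'$ has a zero in $[0,1]$ then has finite measure, equal to the expected range of $W$ on $[0,1]$. Since $r$-minima are $r$-separated, $m$ is finite.

Let $\mathcal Z_\delta$ be the set of right endpoints of the excursions of $\omega'$ from $0$ that are longer than $\delta$. Call $\tau\in\mathcal Z_\delta$ a discrete minimum if it is the first minimizer of $\omega$ on
$$(\mathcal Z_\delta\cap[\tau-r,\tau+r])\cup\{\tau-r,\tau+r\}.$$
The successive points $\tau$ of $\mathcal Z_\delta\cap[0,1]$ are stopping times with $\omega'(\tau)=0$. The condition to the left of $\tau$ depends only on the past. The condition to the right depends only on the right germ, which is independent of the past and has a fixed law. So the intensity $m_\delta$ of the germs of discrete minima is a product measure.

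As $\delta\downarrow0$, the sets $\mathcal Z_\delta$ increase to a dense subset of the zeros of $\omega'$. Hence every $r$-minimum is a limit of discrete minima. Conversely, any such limit $\tau$ minimizes $\omega$ on $[\tau-r,\tau+r]$. It does so strictly a.e., because ties of the minimum on a short rational interval, with another local minimum or with the values at distance $r$, are null. Discrete minima are also $r$-separated, so dominated convergence gives $m_\delta\to m$ weakly. Thus $m$ is a product measure. ∎

Let $\tau_1,\dots,\tau_k$ be more than $2r$ apart, and let $y\in\mathbb R^k$. Define a measure $\mathbf Q_{\tau,y}$ as follows. Place germs with measure $n^-\otimes n^+$ at each $(\tau_j,y_j)$, and join consecutive germs by the bridge measures $B$. On the circle this is done cyclically. On the line the two outer germs are continued by the backward and forward Markov processes.

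**Lemma 2.** *Summing over tuples of $r$-minima that are more than $2r$ apart,*
$$\mathbf Q\Big[\sum_\tau F(\tau,\omega)\Big]=\int d\tau\,dy\;\mathbf Q_{\tau,y}[F(\tau,\cdot)]. \tag{8}$$
*If $\chi$ is constant near each $[\tau_j-r,\tau_j+r]$, then*
$$\mathbf Q_{\tau,y}[R_\chi(\omega)F(\omega-\chi)]=\mathbf Q_{\tau,y-\chi(\tau)}[F]. \tag{9}$$

*Proof.* For successive $r$-minima $\tau$, the times $\tau+r$ are stopping times, and the times $\tau-r$ are stopping times for the reversed process. Lemma 1 and the strong Markov property in both directions give (8) for $\mathbf P$ and $k=1$.

In general, localize $\tau_j$ so that the germs lie in fixed disjoint intervals. The measure $\mathbf Q$ is obtained by taking a copy of $\mathbf P$ on each of these intervals and joining the copies by bridges. Apply the case $k=1$ to each copy, and merge the adjacent bridges by the Chapman–Kolmogorov equation. Formula (9) is the Cameron–Martin formula for the bridges. ∎

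For $L>2r$, let $n_L$ be the measure obtained by joining $n^+$ to $n^-$ with a bridge of duration $L-2r$, restricted to paths that are positive on $(0,L)$. If $L_1,\dots,L_k$ are the spacings of $\tau$ on the circle, then by definition
$$(\Lambda_T)_{\tau,0}\big[\,\cdot\,;\ \omega>0\text{ off }\tau\big]=n_{L_1}\otimes\cdots\otimes n_{L_k}. \tag{10}$$
Now apply (8) to the global minimum under $\Lambda_L$. By (6), its level has Lebesgue distribution, and its location is uniform and independent of the re-rooted path. Hence
$$n_L=L^{-1}g_0(L)\,\mathrm{Law}(e_L),\qquad n_L\big[e^{-\lambda\int\omega}\big]=g(L)/L. \tag{11}$$
In particular, $n_L$ does not depend on $r$.

### 2.2 The Painlevé equation

For $\kappa>0$, let $Y_\kappa(t)=\int_0^tW+\kappa t^2/2$. Let $C_\kappa$ be its greatest convex minorant, and put $\Delta_\kappa=Y_\kappa-C_\kappa$. A *face* is a maximal interval on which $C_\kappa$ is affine, together with the piece of $\Delta_\kappa$ on it. We write $L$ for its length and $a$ for the area under that piece.

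By scaling and the zero–one law, at a fixed time $Y_\kappa$ a.s. crosses its tangent immediately. So the faces cover Lebesgue-almost all of $\mathbb R$. For their lengths the following result is due to Bertoin [2]. We also need their shapes.

**Lemma 3.** *Let $\Pi_\kappa=g_0(L)e^{-\kappa^2L/2}\,dL\;\mathrm{Law}(e_L)$. The face containing $0$ has law proportional to $L\,\Pi_\kappa$, and $0$ is uniformly placed in it. The later faces, indexed by the increase in slope, form an independent Poisson process with intensity $dx\,\Pi_\kappa$.*

*Proof.* Let $\mathbf P^\kappa$ be the image of $\mathbf P$ under the addition of $\kappa t^2/2$. On $[s,t]$ it has density $\exp\{\kappa(\omega'(t)-\omega'(s))-\kappa^2(t-s)/2\}$ with respect to $\mathbf P$. So (7)–(9) hold for $\mathbf P^\kappa$, with every piece weighted by this density.

Decomposing at the global minimum gives $\mathbf P^\kappa=d\tau\,dy\,N^-\otimes N^+$, with finite measures $N^\pm$ on the two half-paths. Under the normalized product $N^-\otimes N^+$, the faces of negative slope are independent of those of positive slope. The map $\omega\mapsto\omega-xt$ preserves $\mathbf P^\kappa$, and for a fixed re-rooted path it preserves $d\tau\,dy$. Hence the faces are stationary in the slope. They therefore have independent increments, and form a Poisson process with some intensity $dx\,\Pi$ (Appendix, (A3)).

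To find $\Pi$, take closed intervals $I_1<I_2$ of length at most $r$ whose $2r$-neighborhoods are disjoint. Let $\delta(\omega)=\min_{I_2}\omega-\min_{I_1}\omega$, and let $L(\omega)$ be the distance between the two minimizers. The map $x\mapsto\delta(\omega-xt)$ is a bi-Lipschitz bijection with derivative $-L(\omega-xt)$. Write $y\mapsto x_y$ for its inverse.

Let $\chi$ equal $0$ near $I_1+[-r,r]$ and $1$ near $I_2+[-r,r]$, and let $\varrho$ be a probability density. Let $F(x,\omega)\ge0$ vanish unless $\omega$ has exactly two global minimizers, one in the interior of each $I_j$. Then
$$\begin{aligned}\mathbf P^\kappa[F(x_0,\omega-x_0t)]&=\int\varrho(y)\,\mathbf P^\kappa[R_{y\chi}F(x_y,\omega-x_yt-y\chi)]\,dy\\&=\int\mathbf P^\kappa[L\,\varrho(\delta)R_{\delta\chi}F(x,\omega-\delta\chi)]\,dx\\&=\int dx\,d\tau_1\,d\tau_2\,dy\;(\tau_2-\tau_1)\,\mathbf P^\kappa_{\tau,(y,y)}[F(x,\cdot)].\end{aligned}$$
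The first equality is (7). The second changes variables from $y$ to $x$, and uses the invariance of $\mathbf P^\kappa$ and $R_{y\chi}$ under affine shifts. The third is (8) and (9).

Lines touching the path at three points occur only on a null set. So the faces have intensity
$$dx\,d\tau_1\,dy\,dL\;N^-\otimes\big(Le^{-\kappa^2L/2}n_L\big)\otimes N^+.$$
Dividing by the total mass of $N^-\otimes N^+$ and using (11) gives $\Pi=\Pi_\kappa$.

Finally, the probability law of $\Delta_\kappa$ is obtained from $\mathbf P^\kappa$ by restricting the value and slope of the minorant at $0$ to $[0,1]^2$. Integrating over $\tau$ weights each face by its length, and Mecke's formula gives the lemma. ∎

*Proof of Theorem 2.* We compare the exponential growth rates of Laplace transforms of $\int\Delta_\kappa$ at two nearby values of $\kappa$.

Assign to each face a cost $c$ with $0\le c\le C(a+L^3)$. Let $\Xi(T)=E\exp(-\sum c)$, where the sum runs either over the faces contained in $[0,T]$ or over those meeting $[0,T]$. In both cases, Lemma 3 and the compensation formula give, for $p>-\kappa^2/2$,
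$$\int_0^\infty e^{-pT}\Xi(T)\,dT=C_0(p)+C_1(p)\int_0^\infty e^{-x\Phi(p)}dx,\qquad\Phi(p)=\Pi_\kappa[1-e^{-pL-c}].$$
The constants $C_0(p),C_1(p)\in(0,\infty)$ come from the faces containing $0$ and $T$. If the increasing function $\Phi$ has a root $P(\kappa,c)>-\kappa^2/2$, this root is therefore the abscissa of convergence in both cases.

For $c=\lambda a$ we have $\Phi(p)=G(p+\kappa^2/2)-\kappa$. Fix $s>0$ and take $\kappa=G(s)$. In a neighborhood of this $\kappa$,
$$P(\kappa,\lambda a)=G^{-1}(\kappa)-\kappa^2/2. \tag{12}$$

Let $[t_0,t_1]$ be a face of $Y_\kappa$, and let $\varepsilon$ be small and of either sign. The minorant $C_{\kappa+\varepsilon}$ lies below the chord of $Y_{\kappa+\varepsilon}$ over $[t_0,t_1]$. Thus on this interval
$$\Delta_{\kappa+\varepsilon}(t)\ge\Delta_\kappa(t)-\varepsilon(t-t_0)(t_1-t)/2.$$
Since also $\Delta_{\kappa+\varepsilon}\ge0$, we get $\lambda\int_{t_0}^{t_1}\Delta_{\kappa+\varepsilon}\ge c_\varepsilon:=\lambda(a-\varepsilon L^3/12)_+$. So the sum of $c_\varepsilon$ over the $\kappa$-faces inside $[0,T]$ is at most the sum of $\lambda a$ over the $(\kappa+\varepsilon)$-faces meeting $[0,T]$. Hence
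$$P(\kappa+\varepsilon,\lambda a)\le P(\kappa,c_\varepsilon),$$
with equality at $\varepsilon=0$.

By (12), the left side has derivative $1/G'(s)-G(s)$ at $\varepsilon=0$. For the right side, $\Pi_\kappa[1-e^{-pL-c_\varepsilon}]$ is differentiable in $(p,\varepsilon)$ at $(s-\kappa^2/2,0)$, by dominated convergence and because $a>0$. Its partial derivatives are
$$\int Le^{-sL}g(L)\,dL=G'(s),\qquad-\frac\lambda{12}\int L^3e^{-sL}g(L)\,dL=-\frac\lambda{12}G'''(s).$$
So the right side has derivative $\lambda G'''(s)/(12G'(s))$. The two derivatives must agree, which gives
$$\frac\lambda{12}G'''=1-GG'.$$
Since $0\le g_0(L)-g(L)\le CL$, we have $G(s)=\sqrt{2s}+O(s^{-2})$ and $G''(s)\to0$. Integrating yields (4).

The difference $d$ of two solutions of (4) satisfies $d''=-(b\sqrt s+O(s^{-2}))d$ for some $b>0$. The energy $\mathcal E=d'^2+b\sqrt s\,d^2$ satisfies $\mathcal E'\ge-O(s^{-2})\mathcal E$, so it stays away from zero unless $d\equiv0$. But $d=O(s^{-2})$ and $d''\to0$ force $\mathcal E\to0$. This proves uniqueness.

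Finally, Watson's lemma gives the expansion
$$G(s)\sim\sqrt{2s}-\sum_{k\ge1}b_k(-\lambda)^ks^{(1-5k)/2},\qquad b_k=\frac{\Gamma((5k-1)/2)\,EA^k}{\sqrt{2\pi}\,k!},$$
and the differentiated expansion for $G''$. Substitution in (4) gives $b_1=1/48$ and
$$2\sqrt2\,b_k=\frac{(5k-4)(5k-6)}{24}\,b_{k-1}+\sum_{i=1}^{k-1}b_ib_{k-i}\qquad(k\ge2).$$
Thus $b_k=2\sqrt2\,a_k/(96\sqrt2)^k$. Since $A$ has Gaussian tails, its Laplace transform is entire, and (5) follows. ∎

## 3 Limit process for convex regression

### 3.1 The problem on a circle

In terms of $u$ and $D$, the conditions (1) read
$$D''=u-\dot W,\qquad\mu:=u''+\lambda\ge0,\qquad D\ge0,\qquad\int D\,d\mu=0. \tag{13}$$
We first solve (13) on the circle of length $T$, where there are no boundary effects. We identify functions on the circle with their periodic extensions.

Let $\Gamma$ be the circle or a dyadic grid in it. Let $\mathcal C_\Gamma$ be the set of continuous $u$ for which $\mu_u=u''+\lambda$ is a nonnegative measure on $\Gamma$. Its total mass is necessarily $\lambda T$. The *knots* of $u$ are the points of $S=\operatorname{supp}\mu_u$.

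The set $\mathcal C_\Gamma$ is compact modulo constants, and $W(u)=T^{-1}W(1)\int u-\int Z_T\,d\mu_u$ is continuous on it. So
$$\phi(u)=\tfrac12\|u\|^2-W(u)$$
has a unique minimizer in $\mathcal C_\Gamma$. Varying the constant shows that $D''=u-\dot W$ has a periodic solution. The derivative of $\phi$ from $u$ towards $v$ is $\int D\,d(\mu_v-\mu_u)$. Thus the minimizer is characterized by (13), with $D\ge0$ required only on $\Gamma$.

Write $(u_T,D_T)$ for the solution when $\Gamma$ is the whole circle. It is stationary. By compactness and uniqueness, the grid solutions converge to it in $C\times C^1$ as the grid is refined.

**Lemma 4.** *Let $T\ge4$ and $R\ge3$, and let $\eta>0$ be smaller than an absolute constant. For every grid of mesh at most $\eta$, the solution satisfies:*

1. *$E\|u\|^2\le CT$ and $E\,\#S\le CT$;*
2. *a given interval of length $R$ contains no knot with probability at most $CR^{-4}$;*
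3. *$[-R,R]$ contains two knots within distance $\eta$ with probability at most $C(R^2\eta^{1/4}+R^{-4})$.*

*Proof.* Write $\dot W=N-\widetilde Z''$, where $N$ contains the Fourier modes of frequency at most $1$ and $\widetilde Z$ contains the others. Then $E\|N\|^2\le CT$ and $E\{\widetilde Z(t)^2+\widetilde Z'(t)^2\}\le C$. So $E\sup_I\widetilde Z^2\le C$ for unit intervals $I$. Testing $\mu$ against a bump function gives
$$\mu(I)\le C(1+\|u\|_{L^2(I+[-1,1])}). \tag{14}$$
It follows that $W(u)=\langle N,u\rangle-\int\widetilde Z\,d\mu\le\frac14\|u\|^2+X$, where $EX\le CT$. Compare $\phi(u)$ with its value at the mean-zero element of $\mathcal C_\Gamma$ that has equal masses. This gives $E\|u\|^2\le CT$ and $EW(u)\le CT$.

By invariance under grid shifts, $E\int_Iu^2\le C|I|$ when $|I|\ge1$. If $I$ contains no knot, then $\int_Iu^2\ge\lambda^2|I|^5/720$. This proves part 2.

Let $V_S$ be the space of periodic linear splines with knots in $S$, and let $P_S$ be the orthogonal projection onto it. The solution is the projection of a Gaussian vector onto a polyhedron, and its derivative is a.e. $P_S$. Stein's identity gives
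$$E\|P_S\psi\|^2=E[W(\psi)\langle u,\psi\rangle]. \tag{15}$$
Summing over an orthonormal basis of $V_\Gamma$ gives $E\,\#S=EW(u)$, which completes part 1.

For part 3, fix a smooth $\chi$ supported in $[-3,3]$ with $\chi'=1$ on $[-2,2]$. Take $\psi(s)=\eta^{-1/2}\chi''((s-t)/\eta)$. Then $|\langle u,\psi\rangle|\le C\eta^{3/2}m$, where $m=\eta+\mu[t-3\eta,t+3\eta]$. We have $Em\le C\eta$ by shift invariance and $Em^2\le C$ by (14). Truncating the Gaussian variable $W(\psi)$ at $\eta^{-1/4}$ in (15) gives
$$E\|P_S\psi\|^2\le C\eta^{9/4}.$$

Suppose that there are knots $\tau<\tau'$ in $[t-2\eta,t+2\eta]$, and that the first knot $\tau''\ge t+1$ is at most $t+4R$. The hat function $v$ with vertices $\tau,\tau',\tau''$ and height $1$ lies in $V_S$. It satisfies $\|v\|^2\le CR$ and
$$\langle v,\psi\rangle=\eta^{3/2}\int\chi\Big(\frac{s-t}\eta\Big)\,dv'(s)=-\eta^{1/2}+O(\eta^{3/2}).$$
Hence $\|P_S\psi\|^2\ge c\eta/R$, and this event has probability at most $CR\eta^{5/4}$. Sum over $t\in\eta\mathbb Z\cap[-R-1,R+1]$, and apply part 2 to $[R+2,2R+2]$. ∎

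For points $\tau_1,\dots,\tau_k$ on the circle with spacings $L_1,\dots,L_k$, let $M=M(L_1,\dots,L_k)$ be the Gram matrix of the hat functions. Its quadratic form is $\sum_jL_j(x_{j-1}^2+x_{j-1}x_j+x_j^2)/3$, and
$$\det M=\operatorname{tr}\{J(L_1)\cdots J(L_k)\}-2\prod_j(-L_j/6). \tag{16}$$
For $k\le2$ this is a direct computation. For $k\ge3$, the last term comes from the two cyclic permutations. The other terms in the expansion of the determinant assign each knot to one of its two intervals. An interval then has weight $1$, $L/3$ or $L^2/9-L^2/36$, according as it receives zero, one or two knots, and these are the entries of $J$.

The trace is at least $2\prod(L_j/3)$. So $\det M$ equals the trace up to a factor in $[1-2^{-k},1+2^{-k}]$.

**Theorem 3.** *For every $T>0$, $u_T$ a.s. has finitely many knots. On the event that there are $k$ knots, their locations $0\le\tau_1<\dots<\tau_k<T$ and the values $x_j=u_T(\tau_j)$ have density*
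$$\det M\;\exp\{-\tfrac12\|u\|^2\}\prod_{j=1}^kg(L_j)\,1\{u'(\tau_j+)>u'(\tau_j-)\}. \tag{17}$$
*Here $u$ interpolates the points $(\tau_j,x_j)$ by arcs. Given $u_T$, the process $D_T$ is as in part 4 of Theorem 1.*

*Proof.* By Brownian scaling, which changes $\lambda$, we may assume $T\ge4$.

*The formula on a grid.* Fix $S=\{\tau_1,\dots,\tau_k\}\subset\Gamma$. The functions that consist of arcs between the points of $S$ form an affine space $u_S+V_S$, where $u_S\perp V_S$. The minimizer of $\phi$ on this space is $u=u_S+P_S\dot W$. Its residual satisfies $D''=u_S-(I-P_S)\dot W$ and $D|_S=0$, so $u$ and $D$ are independent. The grid solution has knot set $S$ exactly when all the jumps of $u'$ are positive and $D\ge0$ on $\Gamma$.

The vector $x=u(\tau)$ has density
$$(2\pi)^{-k/2}(\det M)^{1/2}\exp\{-\tfrac12\|u-u_S\|^2\}.$$
Disintegrate $\Lambda_T$ with respect to Lebesgue measure on the values $\omega(\tau)\in\mathbb R^k$, and let $\Lambda^\tau$ be the Gaussian fiber over $0$. If $u_S$ were zero, then by (6) $D$ would have the law $\Lambda^\tau/\Lambda^\tau[1]$. The shift by $u_S$ multiplies this law by
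$$\exp\{\langle u_S,D''\rangle-\tfrac12\|u_S\|^2\}=\exp\Big\{-\lambda\int D-\tfrac12\|u_S\|^2\Big\}.$$

The transition density from $(0,v)$ to $(0,v')$ in time $L$ is $\sqrt3(\pi L^2)^{-1}\exp\{-2(v^2+vv'+v'^2)/L\}$. So $\Lambda^\tau[1]$ is a Gaussian integral over $v_1,\dots,v_k$ with precision matrix $M(12/L_1,\dots,12/L_k)$. Let $\Theta=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Since $J(12/L)=12L^{-2}\Theta J(L)\Theta$, formula (16) shows that this precision matrix has determinant $\det M\prod(12/L_j^2)$. Hence
$$\Lambda^\tau[1]=(2\pi)^{-k/2}(\det M)^{-1/2}\prod L_j^{-1}.$$
On the event that the knot set is $S$, the law of $(x,D)$ is therefore
$$\det M\;e^{-\|u\|^2/2}\prod_jL_j\,1\{u'(\tau_j+)>u'(\tau_j-)\}\,dx\;\cdot\;e^{-\lambda\int\omega}\,1\{\omega\ge0\text{ on }\Gamma\}\,\Lambda^\tau(d\omega). \tag{18}$$

*Refining the grid.* Take closed intervals $I_1,\dots,I_k$ of length at most $r$ with disjoint $2r$-neighborhoods. Let $f(\tau,\omega)$ be continuous, bounded by $Ce^{-\lambda\int\omega}$, and supported where each $\tau_j$ is interior to $I_j$. We claim that
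$$\sum_{\tau\in\prod(I_j\cap\Gamma)}\Lambda^\tau[f(\tau,\cdot);\ \omega\ge0\text{ on }\Gamma]\longrightarrow\int d\tau\,(n_{L_1}\otimes\cdots\otimes n_{L_k})[f(\tau,\cdot)]. \tag{19}$$

Choose smooth functions $\chi_y$, linear in $y\in\mathbb R^k$, with $\chi_y=y_j$ near $I_j+[-r,r]$. Let $\varrho$ be a continuous, compactly supported probability density on $\mathbb R^k$. Shift the fiber over $0$ to the fiber over $y$ by the Cameron–Martin formula, and integrate against $\varrho(y)$. This gives
$$\Lambda^\tau[F]=\Lambda_T\big[\varrho(y)R_{\chi_y}(\omega)F(\omega-\chi_y)\big|_{y=\omega(\tau)}\big].$$
The condition $\omega-\chi_{\omega(\tau)}\ge0$ on $\Gamma$ forces $\tau_j$ to minimize $\omega$ on $I_j\cap\Gamma$. So the sum in (19) collapses to the single integral
$$\Lambda_T\big[\varrho(y)R_{\chi_y}f(\tau,\omega-\chi_y);\ \omega-\chi_y\ge0\text{ on }\Gamma\big],$$
in which $\tau_j$ and $y_j$ are the location and value of that minimum.

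As the grid is refined, these converge to the location and value of the minimum on $I_j$. Where $f\ne0$, the indicator converges to that of $\{\omega-\chi_y>0\text{ off }\tau\}$, unless $\omega-\chi_y$ is nonnegative with a further zero. Such a tie is null. The factor $\varrho$ confines the constant in (6), so the Gaussian tails of $\sup|Z_T|$ justify dominated convergence. In the limit the $\tau_j$ are $r$-minima. Applying (8), (9) and (10), and then $\int\varrho=1$, proves (19).

By part 3 of Lemma 4, the grid solutions $(\tau,x,D)$ are tight in the space of configurations with finitely many distinct knots. By (18), (19) and a partition of unity, they converge in law. By (11) the limit is the law stated in the theorem. The grid solutions also converge to $(u_T,D_T)$, which completes the proof. ∎

**Remark.** The total mass of (17) gives an independent check of Theorem 2. That theorem yields $EA=\sqrt{2\pi}/48$ and $EA^2=7/2160$. For $T=1$, integrating (17) shows that one, two and three knots have probabilities
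$$1-\frac{\sqrt{2\pi}}{48}\lambda+\frac{\lambda^2}{1080},\qquad\frac{\sqrt{2\pi}}{48}\lambda-\frac{\lambda^2}{540},\qquad\frac{\lambda^2}{1080},$$
up to $O(\lambda^3)$. These add to $1$.

### 3.2 The problem on the line

The *step* at a knot is the quadruple $(x,p,q,L)$, consisting of the value, the left slope, the right slope and the distance to the next knot. For a function $F\ge0$ of $m$ consecutive steps, let $I_T(F)$ be the expected sum of $F$ over the knots of $u_T$, per unit length.

**Lemma 5.** *As $T\to\infty$, $(u_T,D_T)\to_d(u,D)$ locally uniformly. There is a compact set $\mathcal K\subset\{q>\max(p,0),\ L>0\}$ with $\liminf_{T\to\infty}I_T(1_{\mathcal K})>0$.*

*Proof.* The bounds of Lemma 4 pass to $u_T$. The $L^2$ bound and the convexity of $u_T+\lambda t^2/2$ make $u_T$ tight. There is a knot within $O_p(1)$ of the origin, and $D_T=D_T'=0$ there. So $D_T''=u_T-\dot W$ makes $D_T$ tight. Every subsequential limit, taken jointly with $W$, satisfies (13) on $\mathbb R$. By the uniqueness in (A1) it is $(u,D)$. In particular, $u$ is stationary.

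Having $\eta$-separated knots in an open interval is preserved under locally uniform limits. So by Lemma 4 the knots of $u$ are isolated and unbounded in both directions. With positive probability some knot has $q>0$. Otherwise $u$ would be strictly decreasing, contradicting stationarity.

Choose $R$ so that, with probability $c>0$, $u$ has a knot in $(-R,R)$ with $(x,p,q)$ in the interior of a fixed compact subset of $\{q>\max(p,0)\}$. Then choose $\eta$ so that, for all $T\ge4$ and outside an event of probability $c/2$, the knots of $u_T$ in $[-R-1,R+1]$ are $\eta$-separated and $u_T$ has a knot in $[R,1/\eta]$. Along a convergent sequence with $\eta$-separated knots, each knot of the limit is approached by a knot whose value and two slopes converge. Skorokhod's representation now gives the second claim. ∎

*Proof of Theorem 1.* Regard $K$ as a kernel on $\mathbb R^2\times\{0,1\}$. Write $K^m[F]$ for the $m$-step kernel with the factor $F$ inserted, and put $K_\varepsilon=K[e^{-\varepsilon L}]$.

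The map $(q,L)\mapsto(x',p')=(\gamma_{x,q}(L),q-\lambda L)$ has Jacobian $|q|$. So $K$ has the matrix density
$$\sum_q\frac{w(x,q,(q-p')/\lambda)}{|q|},\qquad\text{summed over }q>\max(p,p')\text{ with }q^2=p'^2+2\lambda(x'-x). \tag{20}$$
The density of $K^2$ is positive everywhere. Indeed, a long first step reaches an open set of points $(x_1,p_1)$ with $x_1<x'$ and $p_1<0$, and from these points the positive root in (20) is admissible.

*A trace formula.* Multiply (17) by $e^{-\varepsilon T}$ and integrate over $T$, so that all the spacings become free variables. With the values $x_j$ fixed, we have $dL_j=L_j\,dp_j/|q_j|$. Hence (16) gives, for $k\ge m$,
$$\int_0^\infty e^{-\varepsilon T}I_T(F;\ \#S=k)\,dT=(1+\theta)\operatorname{tr}\big(K_\varepsilon^m[F]\,K_\varepsilon^{k-m}\big),\qquad|\theta|\le2^{-k}. \tag{21}$$
Here the trace is the integral of the cyclic product of the densities (20), with the indicated factors inserted.

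*Construction of $h$.* Near any step in $\mathcal K$, the positive-root term of (20) is continuous with positive entries. So there are a neighborhood $\mathcal N$ of that step, a positive multiple $\alpha$ of the indicator of an open box, and Lebesgue measure $\nu$ on another box (both taken for each label), such that
$$c\,K_\varepsilon[1_{\mathcal N}]\le\alpha\otimes\nu\le K_\varepsilon[1\{L\ge\eta\}],\qquad0\le\varepsilon\le1, \tag{22}$$
as densities, for some $c,\eta>0$. Finitely many such neighborhoods cover $\mathcal K$. By Lemma 5 we may choose one for which
$$\limsup_{\varepsilon\downarrow0}\ \varepsilon\int_0^\infty e^{-\varepsilon T}I_T(1_{\mathcal N})\,dT>0.$$

Put $K_\varepsilon^\circ=K_\varepsilon-\alpha\otimes\nu\ge0$, and define
$$h_\varepsilon=\sum_{n\ge0}(K^\circ_\varepsilon)^n\alpha,\qquad\pi_\varepsilon=\sum_{n\ge0}\nu(K^\circ_\varepsilon)^n,\qquad\zeta_\varepsilon=\nu(h_\varepsilon)=\pi_\varepsilon(\alpha).$$
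As $\varepsilon\downarrow0$ these increase to their values $h,\pi,\zeta$ at $\varepsilon=0$. Expanding the powers of $K_\varepsilon$ gives
$$\sum_{k\ge1}\operatorname{tr}\big((\alpha\otimes\nu)K_\varepsilon^{k-1}\big)=\sum_{n\ge0}\nu K_\varepsilon^n\alpha=\sum_{j\ge1}\zeta_\varepsilon^j.$$
Since $I_T(1\{L\ge\eta\})\le1/\eta$, the upper bound in (22) and formula (21) show that this sum is finite. So $\zeta_\varepsilon<1$ for $\varepsilon>0$. The lower bound in (22) shows that $\limsup\varepsilon/(1-\zeta_\varepsilon)>0$. Hence $\zeta=1$, which gives
$$Kh=h,\qquad\pi K=\pi.$$
The resolvent identity and monotone convergence give
$$\frac{1-\zeta_\varepsilon}\varepsilon=\pi_\varepsilon K\Big[\frac{1-e^{-\varepsilon L}}\varepsilon\Big]h\ \uparrow\ \pi K[L]h=:\bar L,$$
so $0<\bar L<\infty$. Since $\nu K^2h=1$, the function $h$ is finite a.e. It is bounded below on compact sets, because it dominates the positive, lower semicontinuous function $K^2\alpha$.

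*Identification of the law.* In the expansion of $\sum_nK_\varepsilon^n$, the terms with at least $j$ factors $\alpha\otimes\nu$ have $n\ge j$ and add up to
$$\frac{\zeta_\varepsilon^{j-1}}{1-\zeta_\varepsilon}\,h_\varepsilon\otimes\pi_\varepsilon.$$
Keep only these terms in (21). Letting $\varepsilon\downarrow0$ and then $j\to\infty$ gives
$$\liminf_{\varepsilon\downarrow0}\ \varepsilon\int_0^\infty e^{-\varepsilon T}I_T(F;\ \#S\ge m)\,dT\ \ge\ I_*(F):=\pi K^m[F]h/\bar L. \tag{23}$$
Taking $F=1\{L\ge\eta'\}$, using part 1 of Lemma 4 and letting $\eta'\downarrow0$ shows that $\pi(h)<\infty$.

The Markov kernel $K(s,ds')h(s')/h(s)$ thus has an invariant probability proportional to $h\pi$, under which $L$ has finite mean. Concatenate the arcs of this stationary chain, and place the origin uniformly in a length-biased arc. Attach excursions as in part 4. This defines a stationary process $(u_*,D_*)$ whose steps have the intensities $I_*$.

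Let $\Psi$ be a continuous functional of the two paths on $[-R,R]$, with $0\le\Psi\le1$. Given $m$ consecutive steps, integrate the conditional mean of $\Psi$ over those positions of the origin for which these are exactly the arcs meeting $[-R,R]$. Call the result $F_m$. Then
$$E\Psi(u_*,D_*)=\sum_mI_*(F_m),\qquad E\Psi(u_T,D_T)\ge\sum_mI_T(F_m;\ \#S\ge m).$$
Lemma 5, (23) and Fatou's lemma give $E\Psi(u,D)\ge E\Psi(u_*,D_*)$. The same holds for $1-\Psi$. Hence $(u,D)=_d(u_*,D_*)$. This proves parts 2 and 4. It also proves (3), with $h^*(x,q)$ replaced by the row vector
$$\ell(x,q)=\bar L^{-1}\int_{-\infty}^q\pi(x,p)\,dp,$$
where $\pi(x,p)$ denotes the density of $\pi$.

*Uniqueness.* Let $f=Kf\ge0$ be finite a.e. and nonzero. Then $\nu(f)<\infty$, because $f\ge\alpha\,\nu(f)$. Also $\nu(f)>0$, because $f=K^2f>0$. Normalize so that $\nu(f)=1$. Iterating $f=K^\circ_0f+\alpha$ gives $f\ge h$. Since $\nu K^2(f-h)=0$, we conclude that $f=h$ a.e.

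*Time reversal.* The equation $\pi K=\pi$ says that
$$\ell(x,q)=\int_{-\infty}^qdp\int_0^\infty dL\ \ell(\tilde x,\tilde q)\,w(\tilde x,\tilde q,L),$$
where $(\tilde x,\tilde q)$ is the start of the arc of length $L$ that ends at $(x,p)$. Here we used that the flow along arcs preserves area. Reversing an arc changes the signs of its slopes and preserves $\int\gamma^2$. Also $J^{\mathsf T}=\Theta J\Theta$. So $f(x,p)=\Theta\,\ell(x,-p)^{\mathsf T}$ solves $Kf=f$. It is finite a.e. because $\pi(h)<\infty$. By uniqueness, $\ell$ is a positive multiple of $h^*$. Rescaling $h$ proves part 3.

*Iteration.* The Markov chain above has a positive two-step density, so it is irreducible and aperiodic. For $f$ as in part 1, the ratio $f/h$ is bounded. Hence (A4) gives $K^nf/h\to\pi(f)/\pi(h)\in(0,\infty)$ a.e. ∎

## 4 Asymptotics

Let $I=[-a,b]$ be the interval between the knots on either side of $0$.

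**Corollary 1.** *The vector $(H''(0),H'''(0),a,b)$ has the density*
$$\rho(y,v,a,b)=h^*\big(\gamma_{y,v}(-a),\,v+\lambda a\big)\;w\big(\gamma_{y,v}(-a),\,v+\lambda a,\,a+b\big)\;h\big(\gamma_{y,v}(b),\,v-\lambda b\big)$$
*on $\mathbb R^2\times(0,\infty)^2$. The condition $\int\rho=1$ fixes the normalization of $h$.*

*Proof.* Take $m=1$ in (3), and place the origin at distance $a$ from the start of the arc. The map $(x_0,q_1,L_1,a)\mapsto(y,v,a,b)$ preserves volume. ∎

For $\lambda=24$, the limit $U$ in (2) therefore has density $\int\rho\,dv\,da\,db$. The pivots for $r_0(x_0)$ and $r_0'(x_0)$ in (A2) are distributed as $y(a+b)^{1/2}$ and $v(a+b)^{3/2}$ under $\rho$. Their critical values are thus determined by deterministic integrals.

We next find the tails.

**Theorem 4.** *As $x\to\infty$,*
$$\log P(H''(0)>x)\sim-\frac{8\sqrt2}{15\sqrt\lambda}\,x^{5/2},\qquad\log P(H''(0)<-x)\sim-\frac4{15\sqrt\lambda}\,x^{5/2}.$$
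*Moreover,*
$$\limsup_{z\to\infty}\frac{\log P(\mathbb L>z)}{z^2}\le-\frac18<-\frac{3+\sqrt6}{45}\le\liminf_{z\to\infty}\frac{\log P(\mathbb L<-z)}{z^2}.$$
*In particular, $\mathbb L$ is not symmetric, and the conjecture in [5, Section 2.2] is false.*

*Proof.* **Lower bounds.** Consider three profiles, each extended by zero:
$$\xi_+(t)=1-t^2\quad(|t|\le1),\qquad\xi_-(t)=1-(|t|-3)^2\quad(|t|\le4),$$
$$\xi_0(t)=1-(t-2)^2\quad(0\le t\le3),\qquad\xi_0(t)=\tfrac38\,\xi_-\big(t\sqrt{8/3}\big)\quad(t\le0).$$
Their squared norms are $16/15$, $1024/15$ and $(18+6\sqrt6)/5$.

For each profile, the function $v(t)=\frac12\lambda s^2\xi(t/s)$ consists of one or two arcs. It starts from $0$ with positive slope and returns to $0$ with negative slope. If there are two arcs, the slope jumps upwards between them.

Integrate (3) over the configurations whose knots and knot values are within $1$ of those of $v$, with the middle knot, if any, in $[-1,0]$. These perturbations change $\|v\|^2$ by $O(s^4)$. Jensen's inequality gives $g(L)\ge g_0(L)e^{-CL^{5/2}}$. The function $h=Kh$ is nonincreasing in $p$, so it is bounded below on $[-1,1]\times(-\infty,0]$. The probability of these configurations is therefore at least
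$$\exp\{-(1+o(1))\,\lambda^2s^5\|\xi\|^2/8\},\qquad s\to\infty.$$
On them we have, respectively, $u(0)\sim\lambda s^2/2$, $u(0)\sim-4\lambda s^2$ and $\mathbb L\sim-(27\lambda^2s^5/4)^{1/2}$. This gives the three lower bounds.

**Upper bounds.** The weighted law in part 4 of Theorem 1 has density at most $e^{CL^{5/2}}$ with respect to the law of $e_L$. Since $Ee^{c(\max e_1)^2}<\infty$, Jensen's inequality shows that the maximum of such a piece has mean at most $CL^{3/2}(1+L^{5/4})$.

Let $\psi$ be compactly supported with $\|\psi\|=1$, and let $\psi''$ be a measure of total variation $V$. By (13),
$$\langle u,\psi\rangle=W(\psi)+\int D\,d\psi'.$$
Let $B$ be an event determined by $u$, on which $\langle u,\psi\rangle\ge y$ and all arcs meeting the support of $\psi$ have length at most $s$. Markov's inequality, applied conditionally on $u$, gives
$$P(B)\le2P\big\{N(0,1)\ge y-CVs^{3/2}(1+s^{5/4})\big\}. \tag{24}$$

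We first deduce that $X=\|u\|_{L^2(I)}$ satisfies
$$P(X\ge y)\le\exp\{-(\tfrac12-o(1))y^2\}. \tag{25}$$
Fix $\varepsilon>0$. By compactness there is a finite family of smooth unit vectors $\psi$ with the following property. For every interval containing $0$ of length in $[1,2]$, and every quadratic polynomial $f$ on it, some $\psi$ is supported in its interior and has $\langle f,\psi\rangle\ge(1-\varepsilon)\|f\|$.

On $\{y\le X<2y\}$ we have $|I|\le Cy^{2/5}$, since $X^2\ge\lambda^2|I|^5/720$. Also $P(|I|<e^{-y^2})\le Ce^{-y^2}$, since the knots have finite intensity. This leaves $O(y^2)$ dyadic scales for $|I|$. At each scale, apply (24) to the rescaled family, for which $Vs^{3/2}=O(1)$. The error term in (24) is $O(\sqrt y)$. Summing over the scales and over the ranges $[2^jy,2^{j+1}y)$, and letting $\varepsilon\downarrow0$, proves (25).

Now expand $u$ on $I$ in Legendre polynomials $P_0,P_1,P_2$ of the rescaled variable $t\in[-1,1]$. The coefficient of $P_2$ is negative. By the Cauchy–Schwarz inequality,
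$$|I|\,(u(0)_+)^2\le X^2\max_{|t|\le1}\{1+3t^2+5\min(P_2(t),0)^2\}=4X^2.$$
So $\mathbb L>z$ implies $X>z/2$, and (25) gives the bound $-1/8$.

Finally, let $v$ be the rescaled profile $\xi_+$ with $v(0)=x$, or $\xi_-$ with $v(0)=-x$. We claim that
$$\langle u,v\rangle\ge\|v\|^2 \tag{26}$$
when $u(0)\ge x$ in the first case, and when $u(0)\le-x$ in the second. In the first case this follows from $\{u(t)+u(-t)\}/2\ge x-\lambda t^2/2$.

In the second case, $d=u-v$ is convex on $[0,4s]$ and $d(0)\le0$. On this interval $v=k''$, where $k(t)=\lambda t(4s-t)^3/24\ge0$. Integration by parts gives
$$\int_0^{4s}d(t)v(t)\,dt=-d(0)k'(0)+\int_{(0,4s)}k(t)\,d''(dt)\ge0.$$
The same holds on $[-4s,0]$, which proves (26).

Fix a large $R$. An arc longer than $R\sqrt x$ that meets the support of $v$ contains one of the endpoints of that support. By (25) and stationarity, this has probability at most $e^{-cR^5x^{5/2}}$ for large $x$. Outside this event, apply (24) with $\psi=v/\|v\|$ and $y=\|v\|\asymp x^{5/4}$. The error term is $O(x^{5/8})$. This gives the upper bound $\exp\{-(\frac12-o(1))\|v\|^2\}$, which matches the lower bound. ∎

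## 5 Conclusions and related problems

Theorems 1 and 2 describe the law of the invelope completely. They apply to every estimator whose limit is expressed through $H$, including those of [1, 10, 12]. We mention two problems that they leave open.

**A closed form for $h$.** Groeneboom [8] solved Chernoff's heat equation in terms of Airy functions. Here the kernel $K$ is explicit, but its fixed point is obtained by iteration. We do not know whether $h$ itself can be expressed through Painlevé I.

**The likelihood ratio statistic.** The variable $\mathbb D$ of Doss [6] is a functional of two processes driven by the same noise, the invelope and its value-constrained version. Theorem 1 gives the law of the first. A formula for the law of $\mathbb D$ would seem to require the joint law of the two knot sets, which we have not derived.

## A Appendix: Results used in the paper

**(A1)** [9, Theorem 2.1]. With probability one there is a uniquely defined continuous process $H$ satisfying (1). The case of general $\lambda$ follows from $\lambda=24$ by Brownian scaling. We apply the uniqueness to subsequential limits, as in [10].

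**(A2)** [10, Theorem 6.3] and [5, Section 2.2]. In the regression model of Section 1, let $r_0$ be twice continuously differentiable near $x_0\in(0,1)$, with $r_0''(x_0)>0$, and take $\lambda=24$. Then (2) holds. If $\widehat L_n$ is the length of the linear piece of $\widehat r_n$ containing $x_0$, then
$$\sigma^{-1}\Big((n\widehat L_n)^{1/2}(\widehat r_n-r_0)(x_0),\ (n\widehat L_n^3)^{1/2}(\widehat r_n-r_0)'(x_0)\Big)\to_d\big(|I|^{1/2}H''(0),\ |I|^{3/2}H'''(0)\big).$$

**(A3)** [16, Chapter 12]. A marked point process on $\mathbb R$ with at most one mark at each location, no fixed atoms and independent increments is a Poisson process.

**(A4)** [21, Theorem 4]. Suppose that a Markov chain on a countably generated state space is irreducible and aperiodic, and has an invariant probability. Then it converges to that probability in total variation, from almost every starting point with respect to it.
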